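\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cB{\mathcal B}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\cK{\mathcal K}\def\cX{\mathcal X}\def\cC{\mathcal C}
\def\1{\mathbf 1}\def\la{\langle}\def\ra{\rangle}\def\e{\varepsilon}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}\def\dv{\operatorname{div}}
\def\Hess{\operatorname{Hess}}\def\dist{\operatorname{dist}}
\def\fr{\mathrm{free}}

\begin{document}

\title[Decay of waves in trapping media]{Exponential decay of waves in trapping media with a random H\"older density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation $a\,\partial_t^2u=\dv_g(a\nabla_gu)$ on $\R^d$, $d\ge2$, for an arbitrary smooth metric $g$ which is Euclidean outside a compact set. For a class of random weights $a$, H\"older continuous of every order below $\frac12$, we prove that the resolvent almost surely obeys the non-trapping estimate, whatever the trapped set of $g$. It follows that there is a strip free of resonances, and that in odd dimensions the local energy decays exponentially, without loss of derivatives. For smooth weights, one trapped ray makes such decay impossible.
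\end{abstract}
\maketitle

\section{Introduction}

We study the scattering of waves by a bounded inhomogeneity, as described by
\begin{equation}\label{wave}
\partial_t^2u+Lu=0,\qquad L=-a^{-1}\dv_g(a\nabla_g\,\cdot\,),
\end{equation}
on $\R^d$. Here, $g$ is a smooth metric and $a$ is a positive weight, with $g$ Euclidean and $a=1$ outside a compact set. In acoustics, $g$ encodes the speed of sound, and $a$ the density. The rays of \eqref{wave} are the geodesics of $g$, and do not depend on $a$.

If $a$ is smooth and all rays escape to infinity, then
\begin{equation}\label{nontrap}
\big\|\la x\ra^{-1}(L-k^2\mp i0)^{-1}\la x\ra^{-1}\big\|\le\frac Ck
\end{equation}
for large $k$, and in odd dimensions the local energy decays exponentially, \cite{LP,Va}. Ralston proved that a trapped ray excludes any uniform rate of decay, \cite{Ra}. It also excludes lossless local smoothing for the Schr\"odinger equation, \cite{Doi}, and forces a loss of at least a logarithm in estimates of the type \eqref{nontrap}, \cite{BBR}.

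The positive results known under trapping all carry a loss. Sufficiently unstable trapping allows for a strip free of resonances, \cite{NZ}, while stable trapping produces resonances which approach the real axis faster than any power, \cite{TZ}. In general one has logarithmic decay for more regular data, \cite{Bu,Sh}, and polynomial resolvent bounds outside a small set of frequencies, \cite{LSW}.

It is natural to ask whether trapping remains an obstruction when the coefficients are rough. For the operator $L$ with $C^1$ coefficients, Burq, Dehman and Le Rousseau showed that the closely related observability estimate still forces a geometric condition on the rays, \cite{BDL}. H\"older coefficients are known to be capable of confining waves which the rays would carry away, \cite{CZ}. We know of no earlier result in which they release all the waves that the rays would confine.

In this paper, we show that they can do so in every geometry. For each smooth $g$, we construct a random H\"older continuous weight for which \eqref{nontrap} holds almost surely, for all large $k$. In particular, there are such weights arbitrarily close to $1$ in $C^s$, for any $s<\frac12$.

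The mechanism is kinetic. A weight which fluctuates by $t^{1/2}$ over each distance $t$ scatters waves of all high frequencies at the same rate. Their energy should then follow a linear Boltzmann equation, for which no region is a trap. Boltzmann limits were derived by Spohn \cite{Sp}, Erd\"os and Yau \cite{EY}, and Lukkarinen and Spohn \cite{LS}, and in all higher means by Chen \cite{Ch}; see \cite{BDH} for an approach by self-consistent equations. These limit theorems concern initial data chosen independently of the medium. They do not give \eqref{nontrap}, which fails if a single long-lived mode exists among the roughly $k^{d-1}$ modes of frequency $k+O(1)$.

To control all modes at once, we compare the random operator with the one in which its Gaussian variables are replaced by free semicircular variables. The free operator can be factorized, and it is invertible if the Boltzmann equation has a strict supersolution. The comparison rests on a theorem of Bandeira, Boedihardjo and van Handel, \cite{BBH}. As with the crossing estimates of \cite{EY,Ch}, the point is that contractions other than ladders gain a power of the small parameter, in arbitrarily high moments. We reduce this to a bound on one Feynman graph, which follows from Sogge's $L^p$ estimates. The use of $L^p$ bounds in place of crossing integrals is also central in \cite{BDH}.

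We do not treat obstacles, and we do not address here whether the exponent $\frac12$ is optimal.

\section{Definition of the model and statement of main results}

Let $d\ge2$. Let $g$ be a smooth metric and $a_0>0$ a smooth function on $\R^d$. After a dilation, we may assume that $g$ is Euclidean and $a_0=1$ for $|x|\ge1$. We regard both also as defined on the torus $\T=\R^d/(20\Z)^d$. Gradients, Laplacians, balls $B(z,t)$ and integrals refer to $g$, and inner products are antilinear in the first argument. We fix $0<t_0\le\frac14$ such that the injectivity radius of $\T$ is at least $4t_0$.

Let $\psi\in C_c^\infty(\R^d)$ be real, radial, not identically zero, and supported in the unit ball. Let $0\le A\le1$ be smooth and radial, with $A=1$ for $|x|\le2$, and $A>0$ exactly for $|x|<3$. For a disorder strength $\sigma\ge2$ and $\alpha=(z,t)\in\T\times(0,t_0)$, we put
\[
\psi_\alpha(x)=\sqrt\sigma\,A(x)\,\psi\big(t^{-1}\exp_z^{-1}x\big),\qquad dm(\alpha)=t^{-d}\,dz\,dt .
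\]
With $\xi$ a real white noise of intensity $m$, the weight is
\begin{equation}\label{weight}
a=a_0\,e^{2\varphi},\qquad \varphi(x)=\int\psi_\alpha(x)\,\xi(d\alpha).
\end{equation}
The Gaussian field $\varphi$ vanishes for $|x|\ge3$, and $\E|\varphi(x)-\varphi(y)|^2\le C\sigma\dist(x,y)$. Hence, almost surely (a.s.), $a\in C^s$ for all $s<\frac12$.

We define $L$ on $L^2(\R^d,a\,dx)$ by the form $\int a|\nabla u|^2$ with domain $H^1$, and likewise $L_\T$ on $\T$. The resolvent $R(k)=(L-k^2)^{-1}$, $\Im k>0$, continues meromorphically as an operator from $L^2_{\rm comp}$ to $H^1_{\rm loc}$, to $\mathbb C$ for odd $d$, and to the logarithmic plane for even $d$, \cite{SZ}. Its poles are the resonances. For a solution of \eqref{wave}, let
\[
E_r(t)=\int_{|x|<r}a\,\big(|\partial_tu|^2+|\nabla u|^2\big).
\]

\begin{theorem}\label{main}
There is $\sigma_0=\sigma_0(g,\psi,A)$ such that for every $\sigma\ge\sigma_0$, the following statements hold almost surely.
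\begin{enumerate}
\item[(i)] There are $C,k_0$ such that for all $k\ge k_0$ and all real $\eta\ne0$,
\[
\big\|\la x\ra^{-1}(L-k^2-i\eta)^{-1}\la x\ra^{-1}\big\|\le C/k .
\]
\item[(ii)] For every $\chi\in C_c^\infty(\R^d)$ there are $c,C>0$ such that $\chi R(k)\chi$ is holomorphic in $\{|\Re k|\ge1,\ \Im k\ge-c\}$, with $\|\chi R(k)\chi\|\le C/|k|$ there.
\item[(iii)] If $d$ is odd, then for every $r$ there are $c,C>0$ such that
\[
E_r(t)\le Ce^{-ct}E_r(0),\qquad t\ge0,
\]
for all solutions of \eqref{wave} with data in $H^1\times L^2$ supported in $\{|x|<r\}$.
\end{enumerate}
\end{theorem}

A centered Gaussian measure on a separable Banach space charges every ball around the origin. Applying this in the closure of $C^\infty(\T)$ in $C^s(\T)$, we obtain a deterministic statement.

\begin{corollary}\label{cor}
For all $g$ and $a_0$ as above, and all $s<\frac12$ and $\e>0$, there is a weight $a$ with $\|a-a_0\|_{C^s}<\e$ and $a=1$ for $|x|\ge3$, for which {\rm(i)--(iii)} hold.
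\end{corollary}

\subsection{Trapping backgrounds}
No assumption has been made on the geodesic flow. We mention two special cases.

\subsubsection{Example}
Let $c(x)$ be any smooth speed of sound, equal to $1$ for $|x|\ge1$. For $g=c^{-2}dx^2$ and $a_0=c^{d-2}$, \eqref{wave} is the acoustic equation $\partial_t^2u=c^2\rho\,\partial_j(\rho^{-1}\partial_ju)$ with density $\rho=e^{-2\varphi}$. Thus, in $\R^3$, every such medium acquires exponential decay after an arbitrarily small H\"older perturbation of its density.

\subsubsection{Example}
Let some region be isometric to a neighborhood of a great circle in the round sphere, and let $a_0=1$. An open set of rays is then trapped. For $a=1$, the spherical harmonics concentrated on the circle give resonances with $\Im k=O(|k|^{-\infty})$, \cite{TZ}. For the weights of Corollary \ref{cor}, all resonances of large real part lie below a fixed horizontal line.

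\section{Proof of Theorem \ref{main}}

We first prove an estimate on $\T$, in which an absorbing potential takes the place of infinity. Let $\omega=t_0^2/7$, so that the shell $\{3\le|x|\le3+\omega\}$ contains no segment of length $2t_0$. We fix $W\in C^\infty(\T)$ with $0\le W\le1$, which vanishes exactly on $\{|x|\le3+\omega\}$ and equals $1$ outside $\{|x|<4\}$.

\subsection{Reduction to a Gaussian operator}
For $h=1/k$, we define on $\T$
\[
P=h^{-1}(-h^2\Delta-1),\qquad \Lambda=(1+P^2)^{1/2},\qquad \Theta=1+h^\delta\Lambda,
\]
and $Dw=(w,h\nabla w)$. The constant $0<\delta<\frac14$ will be chosen small, depending only on $d$. We note that $D^*D=2+hP\le2\Theta$.

We split $a=e^{2\varphi^\flat+2\varphi^\sharp}$ at the wavelength,
\[
\varphi^\flat=\tfrac12\log a_0+\int_{t>h}\psi_\alpha\,d\xi,\qquad \varphi^\sharp=\int_{t\le h}\psi_\alpha\,d\xi .
\]
The field $\varphi^\flat$ is smooth. For $v=e^{-\varphi^\flat}w$,
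\[
h^{-1}\!\int a\big(|h\nabla v|^2-|v|^2\big)=h^{-1}\!\int e^{2\varphi^\sharp}\big(|h\nabla w-wh\nabla\varphi^\flat|^2-|w|^2\big).
\]
Let $T:H^1\to H^{-1}$ be the operator of this form in $w$, minus $i\sigma W$. Thus,
\begin{equation}\label{Tw}
Tw=h\,e^{-\varphi^\flat}a\,(L_\T-k^2)v-i\sigma Ww .
\end{equation}
Let $J=\operatorname{diag}(-1,I)$ and $J_0=\operatorname{diag}(1,0)$ act on the values of $Dw$. Let $\cB(y_0,y)$ be the matrix
\[
e^{2y_0}\begin{pmatrix}|y|^2-1&-y^{\sf T}\\-y&I\end{pmatrix}
\]
minus its Taylor polynomial of order one at the origin. Expanding in $Z=(\varphi^\sharp,h\nabla\varphi^\flat)$, and integrating the term linear in $\nabla\varphi^\flat$ by parts, we get
\[
T=P-i\sigma W+h^{-1}D^*\big(h^2\Delta\varphi^\flat J_0+2\varphi^\sharp J+\cB(Z)\big)D .
\]
We write this as
\begin{equation}\label{split}
T=T_0+\int V_\alpha\,\xi(d\alpha)+\cR,\qquad T_0=P+\sigma\|\nabla\psi\|_2^2A^2-i\sigma W,
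\end{equation}
with the vertex operators
\begin{equation}\label{vertex}
V_\alpha=h^{-1}D^*\beta_\alpha D,\qquad
\beta_\alpha=\begin{cases}h^2(\Delta\psi_\alpha)J_0&\text{if }t>h,\\ 2\psi_\alpha J&\text{if }t\le h,\end{cases}
\end{equation}
and the remainder
\[
\cR=\tfrac h2\Delta\log a_0+h^{-1}D^*\cB(Z)D-\sigma\|\nabla\psi\|_2^2A^2 .
\]

By Lemma \ref{L2} below, with probability $1-O(h^\infty)$, we have $\|\varphi^\sharp\|_\infty\le1$ and $\|w\|\le C\|Tw\|$ for all $w$. On this event $e^{\varphi^\flat}$ is comparable to $\sqrt a$, and \eqref{Tw} gives
\begin{equation}\label{torus}
\|v\|\le C_1\big(k^{-1}\|(L_\T-k^2)v\|+\|Wv\|\big)
\end{equation}
in the norm of $L^2(a\,dx)$, for all $v$ in the domain of $L_\T$, with a deterministic $C_1\ge1$. If \eqref{torus} holds at $k\ge1$, it holds with a larger constant within distance $1/(6C_1)$ of $k$. We apply the Borel--Cantelli lemma along $k\in(6C_1)^{-1}\mathbb N$. Hence, a.s., \eqref{torus} holds for all large $k$, with a fixed constant. In the rest of this section, constants may depend on the realization.

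\subsection{The resolvent estimate}
If $(-\Delta-k^2)u=f_1$ near the supports of the smooth real functions $p$ and $\zeta$, then integration by parts gives
\begin{align}
\int\Hess p(\nabla u,\nabla\bar u)-\frac14\int\Delta^2p\,|u|^2&=\Re\int f_1\Big(\nabla p\cdot\nabla\bar u+\frac{\Delta p}2\,\bar u\Big),\label{mor}\\
\int\zeta\big(|\nabla u|^2-k^2|u|^2\big)&=\frac12\int\Delta\zeta\,|u|^2+\Re\int\zeta f_1\bar u.\label{lag}
\end{align}

Let $u=(L-k^2-i\eta)^{-1}f$ on $\R^d$. It suffices to consider $0<\eta\le k$. We put
\[
I=\int\la x\ra^{-2}\big(|u|^2+k^{-2}|\nabla u|^2\big),\qquad S=k^{-1}\|\la x\ra f\|,
\]
and let $I_{\rm ext}$ be the part of $I$ from $|x|>3+\omega$. Testing the equation against $u$ gives $\eta\|u\|^2\lesssim kS\sqrt I$ and $\|\nabla u\|^2\lesssim k^2\|u\|^2+kS\sqrt I$. Therefore,
\[
\eta\|u\|\big(\|u\|+\|\nabla u\|\big)\lesssim k^2S\sqrt I .
\]
We choose $p=p(|x|)$ with $p(r)=0$ for $r\le3+\frac\omega4$, $p''>0$ for larger $r$, and $p''=r^{-2}$ for $r\ge4$. Then $\nabla p$ and $\Delta p$ are bounded, $\Delta^2p=O(|x|^{-3})$, and $\Hess p\ge0$, with $\Hess p\gtrsim|x|^{-2}$ for $|x|\ge3+\frac\omega2$. We also choose $\zeta\ge0$ supported in $|x|>3+\frac\omega2$, and equal to $|x|^{-2}$ for $|x|\ge3+\omega$. From \eqref{mor} and \eqref{lag} with $f_1=f+i\eta u$, we obtain
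\[
I_{\rm ext}\lesssim S\sqrt I+k^{-2}I .
\]
Let $\chi=1$ for $|x|\le5$ and $\chi=0$ for $|x|\ge6$. Then
\[
k^{-2}\|(L-k^2)\chi u\|^2\lesssim S^2+S\sqrt I+I_{\rm ext}.
\]
By \eqref{torus} applied to $v=\chi u$, the same bound holds for $\|\chi u\|^2$, and hence for $k^{-2}\|\nabla(\chi u)\|^2$. Altogether, $I\lesssim S^2+S\sqrt I+k^{-2}I$. For large $k$ this gives $I\lesssim S^2$, which proves (i).

\subsection{Resonances and energy decay}
We use an identity due to Vodev, \cite{Vo}. Let $\chi_1\in C_c^\infty$ equal $1$ near $\{|x|\le3\}$. We may assume that $\chi=1$ near the support of $\chi_1$. Let $R_0$ be the Euclidean resolvent, and $R_\chi=\chi R\chi$. We insert $1=\chi_1(2-\chi_1)+(1-\chi_1)^2$ between the factors in
\[
R(k)-R(k_1)=(k^2-k_1^2)R(k)R(k_1),
\]
and use
\[
(1-\chi_1)R=R_0\big(1-\chi_1+[\Delta,\chi_1]R\big),\qquad R(1-\chi_1)=\big(1-\chi_1-R[\Delta,\chi_1]\big)R_0 .
\]
After meromorphic continuation, the result is
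\begin{multline*}
R_\chi(k)-R_\chi(k_1)=(k^2-k_1^2)R_\chi(k)\chi_1(2-\chi_1)R_\chi(k_1)\\
+\big(1-\chi_1-R_\chi(k)[\Delta,\chi_1]\big)\,\chi\big(R_0(k)-R_0(k_1)\big)\chi\,\big(1-\chi_1+[\Delta,\chi_1]R_\chi(k_1)\big).
\end{multline*}
Let $k_1$ be real and large, and $|k-k_1|\le1$. By (i) and the equation, $R_\chi(k_1)$ is $O(k_1^{j-1})$ from $L^2$ to $H^j$, for $j=0,1$. The standard bounds on $R_0$ and Cauchy's formula show that $\chi(R_0(k)-R_0(k_1))\chi$ is $O(|k-k_1|k_1^{j-1})$ between the same spaces. Thus, away from poles,
\[
\|R_\chi(k)\|\le Ck_1^{-1}+C|k-k_1|\,\|R_\chi(k)\| .
\]
It follows that $R_\chi$ is $O(1/k_1)$, and so has no pole, in a disc of fixed radius about $k_1$.

Next, let $k_1\ne0$ be any real number. As $\eta\downarrow0$, the operator $-i\eta(L-k_1^2-i\eta)^{-1}$ tends strongly to the projection onto $\ker(L-k_1^2)$. A pole at $k_1$ therefore requires an $L^2$ eigenfunction. By Rellich's theorem, that eigenfunction vanishes for $|x|>3$, which is a.s.\ impossible by Lemma \ref{L3}. Since the poles are discrete, and $\|R(k)\|\lesssim(|k|\Im k)^{-1}$ for $\Im k>0$, this proves (ii). Negative real parts are covered by complex conjugation.

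Let $d\ge3$ be odd. By Hardy's inequality, $R_\chi(i\eta)$ stays bounded as $\eta\downarrow0$, so $0$ is not a pole. Hence, $R_\chi$ is holomorphic in a half plane $\Im k\ge-c$, and is $O(\la k\ra^{j-1})$ from $L^2$ to $H^j$ there, for $j=0,1$.

Let $u$ be as in (iii), and let $\vartheta(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Then $(\partial_t^2+L)\vartheta u=f$, where $f=\vartheta''u+2\vartheta'\partial_tu$. By finite propagation speed and Poincar\'e's inequality, $f$ has a fixed compact support, and $\|f\|^2_{L^2_{t,x}}\lesssim E_r(0)$. The Fourier--Laplace transform of $\vartheta u$ is $R(k)\hat f(k)$. The Paley--Wiener theorem now yields
\[
\int_1^\infty e^{2ct}E_{r'}(t)\,dt\lesssim E_r(0)
\]
for any fixed $r'$, provided $\chi$ was chosen with a large enough plateau. For large $r'$, finite propagation speed gives $E_r(t)\le E_{r'}(t')$ whenever $t-1\le t'\le t$. This proves (iii). \qed

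\section{Main Lemmata}

We now state the results on which Section 3 depends. From here on, we work on $\T$, and $h$ is small depending on $\sigma$. We write $\sigma^C$ for a bound by a fixed power of $\sigma$, uniform in $h$. Semiclassical notions are those of \cite{Zw}.

Let $\mathcal F$ be the full Fock space over $L^2(m)$. Given a family $Y_\alpha$ of self-adjoint operators on $L^2(\T)$, we put $\varsigma(Y)^2=\|\int Y_\alpha^2\,dm\|$. If this is finite, we define $\ell$ on $L^2(\T)\otimes\mathcal F$ by $(\ell\,\Xi)(\alpha)=Y_\alpha\Xi$, where $\alpha$ is the newly created first variable. For operators $U$ on $L^2(\T)$,
\begin{equation}\label{cuntz}
\ell^*U\ell=\int Y_\alpha UY_\alpha\,dm,\qquad\text{and}\qquad\|\ell\|=\varsigma(Y).
\end{equation}
The operator $Y_\fr=\ell+\ell^*$ is the free semicircular counterpart of the Gaussian operator $Y=\int Y_\alpha\,d\xi$, and $\|Y_\fr\|\le2\varsigma(Y)$. Unless stated otherwise,
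\[
Y_\alpha=\Theta^{-1/2}V_\alpha\Theta^{-1/2},\qquad \widetilde T_0=\Theta^{-1/2}T_0\Theta^{-1/2}.
\]

\begin{lemma}\label{L1}
There is $\sigma_0$ such that for $\sigma\ge\sigma_0$ and all small $h$, the operator $\widetilde T_0+Y_\fr$ is invertible, and its inverse is bounded by $\sigma^C$.
\end{lemma}

\begin{lemma}\label{L2}
Let $\delta$ be sufficiently small, and $\sigma\ge\sigma_0$. There is $C_\sigma$ such that with probability $1-O(h^\infty)$, we have $\|\varphi^\sharp\|_\infty\le1$ and
\[
\|\Theta^{1/2}w\|\le C_\sigma\|\Theta^{-1/2}Tw\|\qquad\text{for all }w\in H^1(\T).
\]
\end{lemma}

\begin{lemma}\label{L3}
Almost surely, no eigenfunction of $L_\T$ vanishes on $\T\setminus\{|x|\le3\}$.
\end{lemma}

These are proved in Sections 5, 6 and 7. The first two proofs use a renormalized propagator, which we define next.

On Euclidean $\R^d$, let $G_0=(-\Delta-1-i0)^{-1}$. With $\hat f(\theta)=\int e^{-i\theta\cdot y}f(y)\,dy$ and $c_d=\frac\pi2(2\pi)^{-d}$, we have $\Im\la f,G_0f\ra=c_d\int_{S^{d-1}}|\hat f|^2$. The Euclidean versions of the vertices \eqref{vertex}, at $t=h\tau$, are
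\[
v_\tau u=\begin{cases}\big(\Delta\psi(\cdot/\tau)\big)\,u&\text{if }\tau>1,\\ -2\dv\big(\psi(\cdot/\tau)\nabla u\big)-2\psi(\cdot/\tau)\,u&\text{if }\tau\le1,\end{cases}
\]
where $\Delta$ acts on the dilated function. For $|\theta|=1$ and $e_\theta(y)=e^{i\theta\cdot y}$, we define the self-energy
\begin{equation}\label{Sigma}
\Sigma=\int_0^\infty\la v_\tau e_\theta,G_0v_\tau e_\theta\ra\,\tau^{-d}\,d\tau .
\end{equation}
It does not depend on $\theta$. The integrand is $O(\min(1,\tau^{-3}))$. Indeed, $G_0$ maps $H^{-1}_{\rm comp}$ to $H^1_{\rm loc}$, and its restriction to a ball of radius $\tau\ge1$ has norm $O(\tau)$, \cite{AH}.

For all $\tau$ and $|\theta'|=1$, the Fourier transform of $v_\tau e_\theta$ at $\theta'$ is $-|\theta-\theta'|^2\tau^d\hat\psi(\tau(\theta'-\theta))$. Therefore,
\begin{equation}\label{kappa}
\kappa(\theta,\theta'):=c_d\int_0^\infty\big|\widehat{v_\tau e_\theta}(\theta')\big|^2\tau^{-d}\,d\tau=\kappa_0|\theta-\theta'|^{3-d},\qquad\kappa_0>0,
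\end{equation}
and $\Im\Sigma=\int\kappa(\theta,\theta')\,d\theta'>0$. We put
\[
F=\sigma\big(\Sigma-\|\nabla\psi\|_2^2\big)A^2+i\sigma W,\qquad G=(P-F)^{-1},
\]
so that $T_0=G^{-1}+\sigma\Sigma A^2$. We note that $|F|\lesssim\Im F\lesssim\sigma$, and that $G^*$ is the complex conjugate of $G$. Let $\1_\alpha$ denote the indicator function of $B(z,t)$.

\begin{lemma}\label{L4}
The operator $G$ exists, $\|\Lambda^{1/2}G\Lambda^{1/2}\|\le\sigma^C$, and
\begin{align}
\|\1_\alpha DGD^*\1_\alpha\|+\|GD^*\1_\alpha\|^2+\|G^*D^*\1_\alpha\|^2&\le\sigma^C\max(t,h),\label{locG}\\
\|\1_\alpha D\Lambda^{-1}D^*\1_\alpha\|&\le C\max(t,h)\log\tfrac1h.\label{locL}
\end{align}
\end{lemma}

\begin{proof}
Let $(P-F)u=f$. Then \eqref{mor} and \eqref{lag} hold with $f_1=k(f+Fu)$. Moreover, $\int\Im F\,|u|^2\le\int|f||u|$, so that $\|Fu\|^2\lesssim\sigma\int|f||u|$.

We first take $p$ equal to $|x|^2/2$ on $\{1\le|x|\le5\}$. Then $\Hess p\ge(1-C\zeta)g$ for a smooth $\zeta\ge0$ supported where $\Im F>0$. By \eqref{mor}, and by \eqref{lag} with this $\zeta$ and with $\zeta=1$,
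\[
\|Du\|^2\lesssim\int\zeta|u|^2+\int\big(|f|+|Fu|\big)|Du|+h\sigma\|u\|^2 .
\]
Since $\zeta\lesssim\Im F$, it follows that
\begin{equation}\label{en}
\|Du\|^2\lesssim\sigma\int|f||Du| .
\end{equation}
As $P-F$ has index zero, $G$ exists, and $\|G\|\lesssim\sigma$. From $PG=1+FG$ and its adjoint version, $\Lambda G$ and $G\Lambda$ are bounded by $\sigma^C$. The first claim follows by interpolation.

Next, we use a multiplier of the type introduced in \cite{PV}. Let $r=\max(t,C_0h)$. Let $\mathfrak d$ be smooth, equal to $\dist(\cdot,z)^2$ near $z$, and bounded below elsewhere, uniformly in $z$. We put $p=(r^2+\mathfrak d)^{1/2}$ and $\mu=r^2p^{-3}\le1/r$. Near $z$, we have $\Hess\mathfrak d=2g+O(\mathfrak d)$ and $|\nabla\mathfrak d|^2=4\mathfrak d$. This gives, on all of $\T$,
\[
\Hess p\ge(\mu-C)g,\qquad|\nabla p|+r|\Delta p|\le C,\qquad|\Delta^2p|+r^{-1}|\nabla\mu|+|\Delta\mu|\le C\mu r^{-2}.
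\]
By \eqref{mor}, and \eqref{lag} with $\zeta=\mu$,
\[
\int\mu|Du|^2\lesssim\sigma\|Du\|^2+\int|f||Du|+\frac{h^2}{r^2}\int\mu|u|^2 .
\]
For large $C_0$ the last term is absorbed, and \eqref{en} yields $\int\mu|Du|^2\lesssim\sigma^2\int|f||Du|$. Hence, $\mu^{1/2}DG\mu^{1/2}$ and $\mu^{1/2}DG$ are bounded by $\sigma^C$, and the same holds with $G^*$.

By duality, $u=GD^*\mu^{1/2}f$ satisfies $\|u\|+\|\mu^{1/2}u\|\le\sigma^C\|f\|$. Testing its equation against $\mu u$ gives
\[
\int\mu|h\nabla u|^2\lesssim\int\mu|u|^2+\|f\|\,\|\mu^{1/2}Du\| .
\]
Since $\mu\gtrsim1/r$ on $B(z,t)$, we obtain \eqref{locG}.

The same proof applies to $F=i$, with absolute constants; in that case \eqref{en} follows directly from $\|u\|^2\le\int|f||u|$ and \eqref{lag}. Let $\Pi^{(n)}$ be the spectral projection of $\sqrt{-\Delta}$ onto $[n,n+1)$. For $n\ge1$, we have $\Pi^{(n)}\le C\Im(n^{-1}(-\Delta-n^2)-i)^{-1}$. Thus, for $k/2\le n\le2k$, we get $\|\1_\alpha D\Pi^{(n)}D^*\1_\alpha\|\lesssim\max(t,h)$. Now \eqref{locL} follows from
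\[
\Lambda^{-1}\lesssim\sum_{k/2\le n\le2k}\frac{\Pi^{(n)}}{1+|n-k|}+h(D^*D)^{-1}.\qedhere
\]
\end{proof}

We shall apply the lemma in the following way. Suppose that $V_\alpha=h^{-1}D^*\beta_\alpha D$ with $|\beta_\alpha|\le\mathfrak m(t)\1_\alpha$, and that $\|\1_\alpha DUD^*\1_\alpha\|\le\varrho\max(t,h)$. Since $\int\1_\alpha(x)\,dz\lesssim t^d$, the Schwarz inequality gives
\begin{equation}\label{var}
\int|\la V_\alpha w',UV_\alpha w\ra|\,dm\lesssim\varrho\,\|Dw'\|\|Dw\|\;h^{-2}\!\int\mathfrak m(t)^2\max(t,h)\,dt .
\end{equation}
For the vertices \eqref{vertex}, we may take $\mathfrak m(t)=C\sqrt\sigma\min(1,h^2/t^2)$. The last factor in \eqref{var}, including $h^{-2}$, is then $O(\sigma)$. The scales $t\notin[h/M,Mh]$ contribute $O(\sigma/M)$ to it.

\section{Proof of Lemma \ref{L1}}

We write $\cS[U]=\int V_\alpha UV_\alpha\,dm$. Let $\cX$ be the generator of the geodesic flow on $S^*\T$, and let
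\[
(Kb)(x,\theta)=\sigma A(x)^2\int\kappa(\theta,\theta')\,b(x,\theta')\,d\theta'
\]
be the gain term of the Boltzmann equation.

\subsection{A supersolution of the Boltzmann equation}

\begin{lemma}\label{super}
For large $\sigma$ there is a smooth function $b>0$ on $S^*\T$, polynomial of degree two in $\theta$ with coefficients $O(\sigma)$, such that $b'=(\Im F-\cX)b$ satisfies
\[
\frac1{2d}\le b'\le C\sigma^2,\qquad Kb\le(1-c\sigma^{-2})\,b' .
\]
\end{lemma}

\begin{proof}
There is $\Phi\in C^\infty(\T)$ with $\Delta\Phi\le-1$ for $|x|\le4$, and $\Phi=C_2(2-|x|^2)$ for $2\le|x|\le4$. To see this, let $\Phi_1$ solve $\Delta\Phi_1=-1$ in $\{|x|<2\}$ with zero boundary values, and let $\Phi_2=C_2(2-|x|^2)$. For large $C_2$, we have $\Phi_2>\Phi_1+1$ at $|x|=1$, and $\Phi_2<\Phi_1-1$ at $|x|=2$. In between, we join $\Phi_1$ to $\Phi_2$ by
\[
\tfrac12(\Phi_1+\Phi_2)-\tfrac12j(\Phi_1-\Phi_2),
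\]
where $j$ is smooth and convex, with $j(y)=|y|$ for $|y|\ge1$. This preserves the inequality $\Delta\Phi\le-1$.

The collision operator $\cC b=\int\kappa(\theta,\theta')(b(\theta)-b(\theta'))\,d\theta'$ commutes with the orthogonal group. It therefore acts on spherical harmonics of degree $1$ and $2$ by scalars $\lambda_1,\lambda_2$, which are positive because $\kappa>0$.

Since $A=1$ for $|x|\le2$, while $A$ and $\Phi$ are radial for $2\le|x|\le4$, there is $\Psi\in C^\infty(\T)$ with $d\Psi=\lambda_1A^2d\Phi$. We normalize it by $\Psi\ge2$. For $|x|\le4$, let
\[
q=\lambda_2^{-1}\big(\Hess\Phi(\theta,\theta)-\Delta\Phi/d\big).
\]
It vanishes for $|x|\ge2$, and we extend it by zero. We put
\[
b=\sigma\Psi+\cX\Phi+\sigma^{-1}q .
\]
Then $\sigma\le b\le C\sigma$ for large $\sigma$. Using $\cX^2\Phi=\Hess\Phi(\theta,\theta)$, we find
\[
b'-Kb=(\sigma W+\sigma A^2\cC-\cX)b=\sigma Wb+\lambda_2q-\Hess\Phi(\theta,\theta)-\sigma^{-1}\cX q .
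\]
For $|x|\le4$ this is at least $\frac1d-O(\frac1\sigma)$, and elsewhere it is at least $\sigma^2-O(1)$. Hence, $b'-Kb\ge\frac1{2d}$. Since $Kb\ge0$ and $b'\le C\sigma^2$, the lemma follows.
\end{proof}

We extend $b'$ to a symbol on $T^*\T$ with the same bounds, constant for large momenta. Let $Q$ be a self-adjoint semiclassical quantization of it. By G\aa rding's inequality, $c\le Q\le C\sigma^2$ for small $h$.

\subsection{Waves emitted from a point}
We next show that, at the scale of the wavelength, $G$ agrees with $G_0$. The waves that return to their source, which would otherwise require an assumption on geodesic loops as in \cite{Ca}, are exponentially damped in $\sigma$.

Fix $n\in\mathbb N$, and let $M=\sigma^n$. Let $B_M$ be the Euclidean ball of radius $M$. Given $z\in\T$, an orthonormal frame at $z$, and $f$ supported in $B_M$, we write
\[
f^h=h^{-(d+1)/2}f\big(h^{-1}\exp_z^{-1}\,\cdot\,\big).
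\]

\begin{lemma}\label{rad}
The errors
\[
\la f^h,Gf^h\ra-\la f,G_0f\ra,\qquad \la Gf^h,QGf^h\ra-c_d\int_{S^{d-1}}b(z,\theta)|\hat f(\theta)|^2\,d\theta
\]
are at most $C_ne^{-c\sigma}\|f\|_{H^3}^2$ in modulus for all small $h$, uniformly in $z$, the frame, and $f\in H_0^3(B_M)$.
\end{lemma}

\begin{proof}
By \eqref{locG}, all four terms are quadratic forms which are bounded on $L^2(B_M)$, uniformly in $h$. The unit ball of $H^3_0(B_M)$ is compact in $H^2$. It therefore suffices to bound the limits superior of the errors by $C_ne^{-c\sigma}\|f\|^2_{H^2}$, for fixed smooth $f$, along sequences $h\to0$ on which $z$ and the frame converge. We first show that for $f,f'\in C_c^\infty(B_M)$,
\begin{equation}\label{rad1}
\limsup\big|\la f'^h,Gf^h\ra-\la f',G_0f\ra\big|\le C_ne^{-c\sigma}\|f\|\|f'\| .
\end{equation}

The function $w=G_0f$ has the expansion
\[
w(y)=|y|^{-(d-1)/2}e^{i|y|}\big(w_\infty(y/|y|)+O(|y|^{-1})\big),
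\]
which may be differentiated in the radial and angular variables. Here $w_\infty$ is a constant multiple of $\hat f|_{S^{d-1}}$, so $\|w_\infty\|\lesssim M^{d/2}\|f\|$. Let $r=\dist(\cdot,z)$ and $0<\e<t_0/4$. Let $\chi_\e(r)$ be a cutoff equal to $1$ for $r\le\e$ and to $0$ for $r\ge2\e$, and put
\[
u_h=\chi_\e(r)\,h^{-(d-1)/2}\,w\big(h^{-1}\exp_z^{-1}\,\cdot\,\big).
\]
In geodesic polar coordinates, $\Delta$ differs from the Euclidean Laplacian by $O(r)\partial_r$, plus angular derivatives of order at most two with bounded coefficients. Consequently,
\[
(P-F)u_h=f^h+e_h+r_h,\qquad r_h=-2i\chi_\e'(r)\,r^{-(d-1)/2}w_\infty\,e^{ir/h},
\]
where $\limsup\|e_h\|\lesssim\sigma\e^{1/2}\|w_\infty\|$ and $\|r_h\|\lesssim\e^{-1/2}\|w_\infty\|$. Thus $Gf^h=u_h-Ge_h-Gr_h$. We have $\la f'^h,u_h\ra\to\la f',w\ra$, and $\|G^*f'^h\|\le\sigma^CM^{1/2}\|f'\|$ by \eqref{locG}. For the last term we use
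\[
Gr_h=i\int_0^{t_0}e^{-is(P-F)}r_h\,ds+Ge^{-it_0(P-F)}r_h .
\]
The semiclassical wave front set of $r_h$ consists of unit covectors pointing away from $z$. It is transported along geodesics with speed $2$. Since $2\e+2t_0$ is less than the injectivity radius, the integral is $O(h^\infty)$ near $z$.

By the choice of $\omega$ and compactness, the integral of $\Im F$ over any geodesic segment of length $2t_0$ is at least $2c_1\sigma$, with $c_1>0$. Egorov's theorem then gives
\[
\limsup\|e^{-it_0(P-F)}r_h\|\lesssim e^{-c_1\sigma}\e^{-1/2}\|w_\infty\| .
\]
Choosing $\e=e^{-c_1\sigma}$, we obtain \eqref{rad1}, and with it the first claim.

For the second claim, let $u=Gf^h$. It is bounded in $L^2$ by \eqref{locG}. By its equation, it is bounded in every semiclassical Sobolev space, and $(-h^2\Delta-1)u\to0$. Let $B$ be a symmetric semiclassical differential operator of order two whose symbol is the polynomial $b$. The principal symbol of $\frac i2[P,B]$ equals $\cX b$ on $S^*\T$. Hence,
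\[
\Im\la Bf^h,u\ra=\Im\la(P-F)u,Bu\ra=\la u,Qu\ra+o(1).
\]
On the other hand, $Bf^h=(f'+O(h))^h$ with $f'=b(z,-i\nabla)f$, and
\[
\Im\la f',G_0f\ra=c_d\int b(z,\theta)|\hat f(\theta)|^2\,d\theta .
\]
The claim follows from \eqref{rad1}.
\end{proof}

\subsection{Recollisions and ladder rungs}
Suppose that $\la w_h,\Theta w_h\ra\le1$ along a sequence $h\to0$. Then $\la w_h,h|P|w_h\ra\to0$, so every semiclassical measure of $w_h$ is carried by $S^*\T$.

\begin{lemma}\label{rung}
If such a sequence has the semiclassical measure $\nu$, then for every $N$,
\begin{align*}
\limsup\Big|\la w_h,\cS[G]w_h\ra-\sigma\Sigma\int A^2\,d\nu\Big|&\le C_N\sigma^{-N},\\
\limsup\Big|\la w_h,\cS[G^*QG]w_h\ra-\int Kb\,d\nu\Big|&\le C_N\sigma^{-N},
\end{align*}
with $C_N$ independent of the sequence and of $\sigma$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $1$, and $w=\chi(-h^2\Delta)w_h$. Then $\|D(w_h-w)\|\to0$. By \eqref{locG} and \eqref{var}, we may replace $w_h$ by $w$. At the cost of an error $\sigma^C/M$, we may also restrict to $t=h\tau$ with $M^{-1}\le\tau\le M$.

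Let $w_z(y)=w(\exp_zhy)$. Then $dm=h^{1-d}\tau^{-d}\,dz\,d\tau$, and
\[
V_\alpha w=\sqrt\sigma\,h^{(d-1)/2}\big(A(z)\,v_\tau w_z+\text{error}\big)^h .
\]
The error is supported in $B_M$, and has $L^2$ norm at most $C_Mh\|w_z\|_{H^2(B_M)}$. Moreover,
\[
\|v_\tau w_z\|_{H^3}\lesssim M^C\|w_z\|_{H^5(B_M)},\qquad\int\|w_z\|^2_{H^5(B_M)}\,dz\lesssim M^d .
\]
By Lemma \ref{rad}, our two quantities therefore equal $\int\mathfrak q_z(w_z)\,dz$, up to $o(1)$ and $O_n(\sigma M^Ce^{-c\sigma})$. Here, $\mathfrak q_z(u)$ is the integral of
\[
\sigma A(z)^2\la v_\tau u,G_0v_\tau u\ra,\qquad\text{respectively}\qquad\sigma A(z)^2c_d\int b(z,\theta')\big|\widehat{v_\tau u}(\theta')\big|^2d\theta',
\]
against $\tau^{-d}d\tau$ over $[M^{-1},M]$.

Let $\zeta$ be a smooth function, supported in a region with a smooth choice of frames. On functions localized at frequency $1/h$, composition with $z\mapsto\exp_zhy$ is the quantization of $e^{i\theta\cdot y}$, up to $O(h)$. Hence,
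\[
\int\zeta(z)\,w_z(y)\overline{w_z(y')}\,dz\longrightarrow\int\zeta(z)\,e^{i\theta\cdot(y-y')}\,d\nu(z,\theta).
\]
All derivatives of the left side in $(y,y')$ are locally bounded, so the convergence holds in $C^\infty_{\rm loc}$. The forms $\mathfrak q_z$ are bounded on $H^2(B_M)$, and norm continuous in $z$. By a partition of unity,
\[
\int\mathfrak q_z(w_z)\,dz\longrightarrow\int\mathfrak q_z(e_\theta)\,d\nu .
\]
By \eqref{Sigma} and \eqref{kappa}, $\mathfrak q_z(e_\theta)$ equals $\sigma\Sigma A^2$, respectively $Kb$, up to $\sigma^C/M$. The exponent $C$ does not depend on $n$, so it remains to take $n=N+C$.
\end{proof}

\subsection{Factorization}
The norm of an operator is at most twice its numerical radius. Thus, Lemma \ref{rung}, applied to nearly maximizing sequences, gives for small $h$
\begin{equation}\label{dyson}
\big\|\Theta^{-1/2}\big(\cS[G]-\sigma\Sigma A^2\big)\Theta^{-1/2}\big\|\le C_N\sigma^{-N}.
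\end{equation}

Let $\Theta_b=Q+h^\delta\Lambda$, so that $c\,\Theta\le\Theta_b\le C\sigma^2\Theta$. We claim that for large $\sigma$ and small $h$,
\begin{equation}\label{gap}
\cS[G^*\Theta_bG]\le(1-c\sigma^{-2})\,\Theta_b .
\end{equation}
Indeed, $G^*\Lambda G\le\sigma^C\Lambda^{-1}$ by Lemma \ref{L4}. By \eqref{locL} and \eqref{var}, the term $h^\delta\Lambda$ thus contributes $O(h^\delta\log\frac1h)\Theta$ to the left side. If $\la w_h,\Theta_bw_h\ra=1$, then any semiclassical measure of $w_h$ satisfies $\int b'\,d\nu\le1$. Hence $\int Kb\,d\nu\le1-c\sigma^{-2}$ by Lemma \ref{super}. Lemma \ref{rung} with $N=3$ now proves \eqref{gap}, with a smaller $c$.

Let $\widetilde G=\Theta^{1/2}G\Theta^{1/2}$, which is bounded by $\sigma^C$. By \eqref{cuntz} and \eqref{gap}, $\widetilde G\ell$ has norm at most $(1-c\sigma^{-2})^{1/2}$ with respect to the inner product defined by $\Theta^{-1/2}\Theta_b\Theta^{-1/2}$. Consequently, $\|(1+\widetilde G\ell)^{-1}\|\le\sigma^C$. Since $V_\alpha$ and $\Theta$ are real, the adjoint of $1+\ell^*\widetilde G$ is the complex conjugate of $1+\widetilde G\ell$. Its inverse therefore obeys the same bound.

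We now use a factorization of the kind employed by Lehner, \cite{Le}:
\[
(1+\ell^*\widetilde G)\,\widetilde G^{-1}\,(1+\widetilde G\ell)=\widetilde G^{-1}+\ell+\ell^*+\Theta^{-1/2}\cS[G]\Theta^{-1/2}.
\]
The left side has an inverse bounded by $\sigma^C$. Since $T_0=G^{-1}+\sigma\Sigma A^2$, the right side differs from $\widetilde T_0+Y_\fr$ by the operator in \eqref{dyson}. Choosing first $N$ and then $\sigma_0$ large proves Lemma \ref{L1}. \qed

\section{Proof of Lemma \ref{L2}}

In this section, $\sigma$ is fixed, and constants may depend on it. For a random variable $\zeta\ge0$, we write $\zeta\prec\lambda$ if $(\E\zeta^p)^{1/p}\le C_{p,\e}h^{-\e}\lambda$ for all $p<\infty$ and $\e>0$. If $\zeta\prec h^c$ with $c>0$, then $\zeta\le h^{c/2}$ with probability $1-O(h^\infty)$.

We use two results on Gaussian series, with $g_i$ independent standard real Gaussian variables. The first is the noncommutative Khintchine inequality, \cite[\S9.8]{Pi2}. For $p\ge2$, in the Schatten norms,
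\[
\Big(\E\big\|\textstyle\sum g_iU_i\big\|_p^p\Big)^{1/p}\le C\sqrt p\,\max\Big(\big\|(\sum U_i^*U_i)^{1/2}\big\|_p,\ \big\|(\sum U_iU_i^*)^{1/2}\big\|_p\Big).
\]
It implies that for any family $Y_\alpha$, and any orthogonal projection $\Pi'$ of rank at most $h^{-C}$,
\begin{equation}\label{nck}
\|Y\Pi'\|\prec\varsigma(Y).
\end{equation}
Indeed, both square functions have norm at most $\varsigma(Y)^2$, and trace at most $h^{-C}\varsigma(Y)^2$.

The second is \cite[Theorem 2.1]{BBH}. Let $U_0,\dots,U_n$ be self-adjoint $N\times N$ matrices, and let $s_i$ be a free semicircular family. Put
\[
\varsigma^2=\Big\|\sum_{i\ge1}U_i^2\Big\|,\qquad v^2=\sup_{\tr|U|^2\le1}\sum_{i\ge1}|\tr U_iU|^2 .
\]
Then, with probability at least $1-e^{-y^2}$, the spectrum of $U_0+\sum g_iU_i$ lies within distance
\begin{equation}\label{bbh}
C\big((v\varsigma)^{1/2}(\log N)^{3/4}+vy\big)
\end{equation}
of the spectrum of $U_0\otimes1+\sum U_i\otimes s_i$.

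\subsection{The remainder}
The fields $\varphi^\sharp$, $h\nabla\varphi^\flat$ and $h^2\Delta\varphi^\flat$ have means and variances $O(h)$, and their increments have variance $O(\dist(x,y))$. This remains true if $t$ is restricted to a subinterval. By the inequalities of Dudley and Borell, their suprema are $\prec h^{1/2}$, with Gaussian tails. In particular,
\[
\|\cB(Z)\|_\infty\prec h,\qquad\|d\cB(Z)\|_\infty\prec h^{1/2},
\]
and the assertion on $\varphi^\sharp$ holds.

Let $\Pi_1$ be the spectral projection onto $\{-h^2\Delta\le2\}$, and $\Pi_1^\perp=1-\Pi_1$. Then $\|D\Theta^{-1/2}\Pi_1^\perp\|^2\le3h^{1-\delta}$. Hence, for $U=\Theta^{-1/2}h^{-1}D^*\beta D\Theta^{-1/2}$,
\begin{equation}\label{off}
\|\Pi_1^\perp U\Pi_1^\perp\|\le3h^{-\delta}\|\beta\|_\infty .
\end{equation}
For self-adjoint $U$, we also have $\|U\|\le2\|U\Pi_1\|+\|\Pi_1^\perp U\Pi_1^\perp\|$. Finally, since $\Theta^{-1}\le h^{-\delta}\Lambda^{-1}$, \eqref{var} applies to $\Theta^{-1}$ with $\varrho=Ch^{-\delta}\log\frac1h$. In particular, $\varsigma(Y)\lesssim h^{-\delta}$.

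We claim that
\begin{equation}\label{rem}
\|\Theta^{-1/2}\cR\,\Theta^{-1/2}\|\prec h^{1/4}.
\end{equation}
The fields $\varphi^\sharp$ and $\varphi^\flat$ are independent, and
\[
\E(\varphi^\sharp)^2=\sigma A^2\|\psi\|_2^2\,h+O(h^2),\qquad\E|h\nabla\varphi^\flat|^2=\sigma A^2\|\nabla\psi\|_2^2\,h+O(h^{3/2}).
\]
Therefore,
\[
\E\cB(Z)=h\sigma A^2\big(2\|\psi\|_2^2J+\|\nabla\psi\|_2^2J_0\big)+O(h^{3/2}).
\]
The $J_0$ term cancels in $\cR$. For the $J$ term, we have
\[
\la w',D^*A^2JDw\ra=\la A^2w',hPw\ra+O(h)\|Dw'\|\|Dw\|,
\]
and $(D^*D)^{-1}(hP)^2\le h|P|\le h^{1-\delta}\Theta$. Its contribution to \eqref{rem} is thus $O(h^{(1-\delta)/2})$.

It remains to bound
\[
U(Z)=\Theta^{-1/2}h^{-1}D^*\big(\cB(Z)-\E\cB(Z)\big)D\Theta^{-1/2}.
\]
By \eqref{off}, we need only consider $U(Z)\Pi_1$. Pisier's inequality, \cite[Theorem 2.2]{Pi1}, gives
\[
\E\|U(Z)\Pi_1\|^p\le(\pi/2)^p\,\E\|dU(Z)[Z']\Pi_1\|^p,
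\]
where $Z'$ is an independent copy of $Z-\E Z$. Conditionally on $Z$, the operator $dU(Z)[Z']$ is Gaussian, and its vertices satisfy the hypothesis of \eqref{var} with
\[
\mathfrak m(t)=C\|d\cB(Z)\|_\infty\min(1,h/t).
\]
Its parameter $\varsigma$ is thus $O(h^{-\delta/2}\log\frac1h)\|d\cB(Z)\|_\infty$. Now \eqref{nck} proves \eqref{rem}.

\subsection{Reduction to a matrix}
We call $\alpha$ central if $h^{1+4\delta}\le t\le h^{1-4\delta}$. Let $\Pi$ be the spectral projection onto $\{\sqrt{-\Delta}\le h^{-1-8\delta}\}$. We put $Y'_\alpha=\Pi Y_\alpha\Pi$ for central $\alpha$, and $Y'_\alpha=0$ otherwise. For $Y''_\alpha=Y_\alpha-Y'_\alpha$, we claim that
\begin{equation}\label{trunc}
\varsigma(Y'')\lesssim h^\delta,\qquad\|Y''\|\prec h^\delta .
\end{equation}

By \eqref{var} with $M=h^{-4\delta}$, the non-central $\alpha$ contribute $O(h^{3\delta}\log\frac1h)$ to $\int\|Y''_\alpha w\|^2dm$, for $\|w\|=1$. For central $\alpha$, we split $w=\Pi_1w+\Pi_1^\perp w$. Each derivative of $\psi_\alpha$ costs at most a factor $h^{-1-4\delta}$, so that
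\[
Y''_\alpha\Pi_1=(1-\Pi)Y_\alpha\Pi_1=O(h^\infty).
\]
The central set has measure at most $h^{-C}$, so this part is negligible. The part $\Pi_1^\perp w$ contributes $O(h^{1-2\delta}\log\frac1h)$, by \eqref{var} and the bound on $D\Theta^{-1/2}\Pi_1^\perp$. This proves the first claim in \eqref{trunc}. The second follows from \eqref{nck} for $Y''\Pi_1$, and from \eqref{off} for $\Pi_1^\perp Y''\Pi_1^\perp$.

\subsection{The crossing estimate}
Let $\Gamma(\alpha,\alpha')=\tr Y'_\alpha Y'_{\alpha'}$. This is the kernel of a real, nonnegative operator of finite rank on $L^2(m)$. The parameter $v^2$ of $Y'$ is its norm, which we do not know to be small. We estimate instead the graph in which two vertices are joined by three propagators.

\begin{lemma}\label{cross}
With $C$ depending only on $d$ in the exponent,
\[
\Big\|\iint\Gamma(\alpha,\alpha')\,Y'_\alpha Y'_{\alpha'}\,dm(\alpha)\,dm(\alpha')\Big\|\lesssim h^{1/4-C\delta}.
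\]
\end{lemma}

\begin{proof}
All integrals are over central values. Let $H=D\Theta^{-1/2}\Pi$ and $\cK=HH^*$. Then $\|H\|^2\le2$, and $Y'_\alpha=h^{-1}H^*\beta_\alpha H$ with $|\beta_\alpha|\lesssim\1_\alpha$. Let $n(\alpha,\alpha')$ be the Hilbert--Schmidt norm of $\1_\alpha\cK\1_{\alpha'}$. The quadratic form of our operator at $w$ is at most
\[
Ch^{-4}\iint n(\alpha,\alpha')^3\,\|\1_\alpha Hw\|\,\|\1_{\alpha'}Hw\|\,dm\,dm .
\]
Put $r=h^{1-4\delta}$, so that $\int\1_\alpha(x)\,dm\lesssim r$. By H\"older's inequality,
\[
n(\alpha,\alpha')^3\lesssim r^d\iint\1_\alpha(x)\1_{\alpha'}(y)\,|\cK(x,y)|^3\,dx\,dy .
\]
The Schur test thus bounds the norm in question by
\begin{equation}\label{schur}
Ch^{-4}r^{2d+2}\sup_x\|\cK(x,\cdot)\|_{L^3}^3 .
\end{equation}

Sogge's estimates, \cite{So}, state that
\[
\|\Pi^{(n)}\|_{2\to\infty}\lesssim\la n\ra^{(d-1)/2},\qquad\|\Pi^{(n)}\|_{2\to3}\lesssim\la n\ra^{e},\qquad e=\max\Big(\frac{d-1}{12},\frac{d-3}6\Big).
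\]
By the elliptic estimate $\|\nabla u\|_p\lesssim\la n\ra\|u\|_p+\la n\ra^{-1}\|\Delta u\|_p$, they hold for $D\Pi^{(n)}$ with an extra factor $1+hn$. On the range of $\Pi^{(n)}$, we have $\Theta^{-1}\lesssim h^{-\delta}(1+|n-k|)^{-1}$. Summing over $n\le h^{-1-8\delta}$ gives
\[
\|\cK(x,\cdot)\|_{L^3}\lesssim h^{-(d-1)/2-e-C\delta}.
\]
Up to $C\delta$, the exponent of $h$ in \eqref{schur} is therefore
\[
\frac{d-1}2-3e=\min\Big(\frac{d-1}4,1\Big)\ge\frac14.\qedhere
\]
\end{proof}

We fix $\delta\le\frac1{64}$ so small that the exponent in Lemma \ref{cross} is at least $\frac3{16}$. Let $e_i$ be real orthonormal eigenfunctions of $\Gamma$ with eigenvalues $\gamma_i>0$, and let $U_i=\int Y'_\alpha e_i(\alpha)\,dm$. Then
\[
Y'=\sum g_iU_i,\qquad Y'_\fr=\sum U_i\otimes s_i,\qquad\tr U_iU_j=\gamma_i\delta_{ij},
\]
and the operator in Lemma \ref{cross} is $\sum\gamma_iU_i^2$. We split $Y'=Y^{(1)}+Y^{(2)}$, according to whether $\gamma_i\le h^{1/8}$ or $\gamma_i>h^{1/8}$. The first part has $v\le h^{1/16}$ and $\varsigma\lesssim h^{-\delta}$. For the second part,
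\begin{equation}\label{Y2}
\varsigma(Y^{(2)})^2\le h^{-1/8}\Big\|\sum\gamma_iU_i^2\Big\|\lesssim h^{1/16}.
\end{equation}
Hence $\|Y^{(2)}\|\prec h^{1/32}$, by \eqref{nck}.

\subsection{Conclusion}
The off-diagonal blocks of $\widetilde T_0$ with respect to $\Pi$ come from a bounded multiplication operator, and are $O(h^{(1-\delta)/2})$. The block on the range of $1-\Pi$ has real part at least $1$.

We discard from $\widetilde T_0+Y_\fr$ these off-diagonal blocks, together with $Y''_\fr$ and $Y^{(2)}_\fr$. By \eqref{trunc} and \eqref{Y2}, this changes the operator by $o(1)$. What remains is block diagonal. By Lemma \ref{L1}, the operator $\Pi\widetilde T_0\Pi+Y^{(1)}_\fr$ is therefore invertible on the range of $\Pi\otimes1$, uniformly in $h$.

We apply \eqref{bbh}, with $y=\log\frac1h$, to the self-adjoint matrix
\[
\begin{pmatrix}0&\Pi\widetilde T_0\Pi+Y^{(1)}\\ \Pi\widetilde T_0^*\Pi+Y^{(1)}&0\end{pmatrix}.
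\]
Its dimension is at most $h^{-C}$, and it has $v\lesssim h^{1/16}$ and $\varsigma\lesssim h^{-\delta}$. The distance \eqref{bbh} thus tends to zero, while the free counterpart has a fixed spectral gap around $0$. With probability $1-O(h^\infty)$, the matrix $\Pi\widetilde T_0\Pi+Y^{(1)}$ therefore has a uniformly bounded inverse.

Finally, we restore the discarded blocks, $Y''$, $Y^{(2)}$, and the remainder. By \eqref{rem}, \eqref{trunc} and \eqref{Y2}, their norms are $o(1)$ with probability $1-O(h^\infty)$. In view of \eqref{split}, $\Theta^{-1/2}T\Theta^{-1/2}$ has a uniformly bounded inverse with that probability. This proves Lemma \ref{L2}. \qed

\section{Proof of Lemma \ref{L3}}

Unique continuation is not available for H\"older coefficients in general, so we use the randomness once more. Let $\Omega=\T\setminus\{|x|\le3\}$. For $E>0$, let $\mathcal N_E$ be the set of $\varphi\in C(\T)$ for which the operator with weight $a_0e^{2\varphi}$ has an eigenfunction which vanishes on $\Omega$ and has eigenvalue at most $E$.

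The set $\mathcal N_E$ is closed. Indeed, normalized eigenfunctions of this kind are bounded in $H^1$, and their weak limits are again such eigenfunctions. By unique continuation for the smooth weight $a_0$, we have $0\notin\mathcal N_E$. Hence there is $\eta(E)>0$ such that $\|\varphi\|_\infty\le\eta(E)$ implies $\varphi\notin\mathcal N_E$.

Expanding $\xi$ in an orthonormal basis gives $\varphi=\sum g_j\varphi_j$. The series converges uniformly a.s., by the It\^o--Nisio theorem. Let $\varphi'$ be its $n$-th partial sum, and $\varphi''=\varphi-\varphi'$. Given $E$, consider the event
\[
\|\varphi'\|_\infty\le M,\qquad\|\varphi''\|_\infty\le\eta(E'),\qquad\text{where }E'=(1+E)e^{4M}.
\]
Its probability is as close to $1$ as we wish, if first $M$ and then $n$ are large. We condition on $\varphi''$ and on the direction of $(g_1,\dots,g_n)$. Then $\varphi'=\tau\varphi_*$, where $\varphi_*$ is fixed and $\tau>0$ has a density. It suffices to show that $\tau\varphi_*+\varphi''\in\mathcal N_E$ for at most countably many $\tau$ with $\tau\|\varphi_*\|_\infty\le M$.

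Let $a_\tau$ be the corresponding weight. Let $\mathfrak a_\tau$ and $\mathfrak b_\tau$ be the operators on $H^1(\T)$ of the forms $\int a_\tau(|\nabla u|^2+|u|^2)$ and $\int a_\tau|u|^2$. Then $\mathfrak a_\tau^{-1/2}\mathfrak b_\tau\mathfrak a_\tau^{-1/2}$ is an analytic family of compact, injective, self-adjoint operators. Its eigenvalues are $(1+\lambda)^{-1}$, where $\lambda$ runs over the eigenvalues of $L_\T$ with weight $a_\tau$.

By Rellich's perturbation theorem, \cite[Ch.~VII]{Ka}, the eigenvalues form analytic branches, with analytic bases of eigenfunctions. Differentiating the Rayleigh quotient gives
\[
\Big|\frac d{d\tau}\log(1+\lambda)\Big|\le4\|\varphi_*\|_\infty .
\]
Each branch thus extends to all $\tau\in\R$. Outside a countable set of $\tau$, distinct branches do not meet. Each eigenspace is then spanned by the basis $u_1(\tau),\dots,u_J(\tau)$ of one branch.

Suppose that this branch satisfies $\lambda(\tau)\le E$ at some $\tau>0$ with $\tau\|\varphi_*\|_\infty\le M$. Then $\lambda(0)\le E'$. Since $\varphi''\notin\mathcal N_{E'}$, the analytic function
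\[
\tau\longmapsto\det\Big(\int_\Omega\overline{u_i(\tau)}\,u_j(\tau)\Big)_{i,j\le J}
\]
is not zero at $\tau=0$. Its zeros are therefore isolated, and away from them no eigenfunction of the branch vanishes on $\Omega$. There are countably many branches, so $\mathcal N_E$ has probability zero for every $E$. This proves Lemma \ref{L3}. \qed

\end{document}
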